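\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\title{Infinitely many time-periodic solutions of Hamiltonian wave equations with local nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a forced wave equation on the circle with values in a torus, such as the forced sine-Gordon equation, has infinitely many geometrically distinct periodic solutions of finite energy for almost every period. The potential is an arbitrary $C^3$ function. It need not be regularizing, small, convex or symmetric, and no nondegeneracy is assumed. In particular, the cup-length and Betti number estimates of the Arnold conjecture hold for these equations at almost every period. We overcome the small divisor problem by combining Smith theory with the monotonicity of the action in the frequency.
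\end{abstract}

\tableofcontents

\section*{Introduction}
Topology forces Hamiltonian systems to have periodic orbits. A pendulum driven by a periodic force of mean zero has at least two \cite{MW}, and Conley and Zehnder proved the Arnold conjecture for tori \cite{CZ}. These theorems hold for Hamiltonians of any size. It is natural to ask what remains of them when the pendulum is replaced by a field, that is, for the forced sine-Gordon equation and its vector-valued relatives.

The obstacle is the spectrum of the wave operator on periodic functions. Global variational methods apply when the time and space periods are commensurable, mostly for monotone nonlinearities; see \cite{Ra,BN} and the survey \cite{Br}. For badly approximable ratios one can treat nonlinearities with a restricted Lipschitz constant \cite{Mc}. Both classes of periods have measure zero. For almost every period the eigenvalues accumulate at zero and at every other real number. The known results for local nonlinearities are then perturbative and rest on Nash--Moser or KAM schemes, see e.g.\ \cite{CW,BaB,BeB}.

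Fabert and Lamoree \cite{FL1}, following \cite{Fa}, brought Floer's methods to this problem. For Diophantine periods they obtain a periodic solution without any smallness assumption, as well as a cup-length estimate. The theory is developed further in \cite{FL2,FL3}. Its price is that the nonlinearity must be regularizing: their sine-Gordon equation contains $\sin(\varphi*\psi)*\psi$, with a kernel $\psi$ smooth enough to compensate for the small divisors.

In this paper we remove the kernel for wave equations on the circle with values in a torus $\T^d$. We show that for almost every period there are \emph{infinitely many} solutions of that period in every homotopy class. We know of no earlier result which gives even one solution of this problem for almost every period without a smallness assumption. Infinite multiplicity at a fixed period has no counterpart for the pendulum, and it can fail at individual Diophantine periods.

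The action decreases with the frequency, at a rate equal to the kinetic energy. As in Struwe's monotonicity trick \cite{St}, which was used in a small divisor problem by Berti and Bolle \cite{BeB}, a critical value which moves slowly therefore gives compactness. The difficulty is that every interval of frequencies contains infinitely many resonances, and at each of them the Morse index jumps and minimax values break down. We show that slowly moving critical values survive all the same. At bounded kinetic energy the action is nearly even in the high modes, and Smith theory is insensitive to jumps of the index. Filtered Smith theory appears in symplectic dynamics in work of Seidel \cite{Se} and Shelukhin \cite{Sh}, and our use of an approximate symmetry is in the spirit of \cite{BaBe}. Multiplicity comes from the fact that, near a rational frequency, a travelling kink--antikink pair costs almost no action.

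We use finite-dimensional Morse theory in place of pseudoholomorphic curves. The argument is specific to the wave equation in one space dimension, and we make no claim about the other equations in \cite{FL1} or about higher regularity of the solutions.

The paper is organized as follows. Section \ref{s:eq} introduces the equation and Section \ref{s:dio} the Diophantine facts. Section \ref{s:main} states the main theorem. Section \ref{s:fd} treats the finite-dimensional approximations, Section \ref{s:sd} the approximate symmetry, and Section \ref{s:smith} its topological consequence. In Section \ref{s:spec} we pass from minimax values to periodic solutions. Section \ref{s:kink} compares two minimax values, Section \ref{s:end} completes the proof, and Section \ref{s:cup} records the cup-length estimate.

\section{Wave equations with local nonlinearities}\label{s:eq}
Put $\T=\R/2\pi\Z$. Fix $d\ge1$, a potential $F\in C^3(\T^2\times\T^d)$ and an exterior force $g\in C^2(\T^2,\R^d)$ of mean zero. For $\omega>0$ consider
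\begin{equation}\label{eq}
\omega^2u_{tt}-u_{xx}=f(u):=\nabla F(t,x,u)+g(t,x),\qquad (t,x)\in\T^2,
\end{equation}
where $\nabla$ is the gradient in $u$. A \emph{solution} is a weak solution $u\in H^1(\T^2,\R^d)$. We identify solutions which differ by a constant in $2\pi\Z^d$, so the mean value $\bar u$ lies in $\T^d$. The function $\varphi(t,x)=u(\omega t,x)$ has period $T=2\pi/\omega$ and solves
\[
\varphi_{tt}-\varphi_{xx}=\nabla F(\omega t,x,\varphi)+g(\omega t,x).
\]
Since the right side is bounded, the linear energy estimate shows that $(\varphi,\varphi_t)$ is a continuous curve in $H^1\times L^2$. Thus solutions are periodic orbits of the Hamiltonian flow on the energy space.

\begin{example}[Sine-Gordon equation]
For $d=1$ and $F=-A(t,x)\cos u$ we get $\omega^2u_{tt}-u_{xx}=A\sin u+g$. This is the equation of \cite[Example 1.1]{FL1} with the kernel replaced by the Dirac mass.
\end{example}

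We use the parameter $\nu=\omega^2$ and restrict it to an arbitrary compact interval $\Omega\subset(0,\infty)$. Constants denoted by $C$, or implied by $O$ and $\asymp$, depend only on $F$, $g$, $d$ and $\Omega$. Integrals over $\T^2$ are normalized, and $\|\cdot\|$ is the $L^2$-norm. The Fourier coefficient of $u$ at the mode $k=(l,j)$, with $l$ dual to $t$, is $u_k$. The projections $\Pi_{\le N}$ and $\Pi_{>N}$ refer to the size of $|l|$. The operator $L_\nu=\nu\partial_t^2-\partial_x^2$ has eigenvalues
\[
\lambda_k=\lambda_k(\nu)=j^2-\nu l^2,
\]
and we write $\langle\lambda_k\rangle=1+|\lambda_k|$. Solutions are the critical points of the action
\[
\A_\nu(u)=\int_{\T^2}\Big(\tfrac12|u_x|^2-\tfrac\nu2|u_t|^2-F(t,x,u)-g\cdot u\Big).
\]
Note that $\partial_\nu\A_\nu=-P$, where $P(u)=\frac12\|u_t\|^2$.

\section{Diophantine approximation}\label{s:dio}
We work on intervals of frequencies lying just below a rational number.

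\begin{definition}
For coprime $p,q\ge1$ and an integer $a\ge8$, the \emph{cusp} $I(p,q,a)$ is the interval
\[
I=\{\nu:\ 1\le aq^2(p/q-\sqrt\nu)\le2\}.
\]
We only consider cusps contained in $\Omega$, so that $|I|\asymp1/(aq^2)$.
\end{definition}

\begin{lemma}\label{l:cusp}
Let $I=I(p,q,a)$ be a cusp.
\begin{enumerate}
\item[(a)] If $\nu\in I$, $k\neq0$ and $|l|\le aq/4$, then $\lambda_k\ne0$.
\item[(b)] Suppose that $q\ge a$ and $|\omega_*-p/q|\le q^{-2}$, where $|j-\omega_*l|\ge\gamma l^{-2}$ for all integers $j$ and $l\ge1$, with $0<\gamma\le1$. Then the eigenvalues in (a) satisfy $|\lambda_k|\ge\gamma/(C(1+|l|))$.
\item[(c)] For $Y\ge aq/8$, the average over $I$ of $\sum_{Y<|l|\le2Y}\langle\lambda_k\rangle^{-2}$ is at most $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $l>0$ and $j\ge0$. Then $|\lambda_k|\ge\omega l|j-\omega l|$ and
\[
j-\omega l=(qj-pl)/q+l(p/q-\omega).
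\]
For $l\le aq/4$ the last term lies in $(0,1/(2q)]$, which proves (a).

In (b), if $qj=pl$, then $l\ge q$ and $l|j-\omega l|\ge1/a\ge1/l$. Otherwise $|j-\omega l|\ge\frac12|j-pl/q|\ge1/(2q)$, which suffices for $l\ge q$. For $l<q$ we use $|j-\omega_*l|\le2|j-pl/q|\le4|j-\omega l|$.

For (c), fix $\Lambda\ge1$ and put $y=\Lambda/Y$. If $Y<l\le2Y$ and $|\lambda_k|\le\Lambda$, then $|j-\omega l|\le Cy$. For given $k$ this happens on a subset of $I$ of measure at most $C\min(y/Y,|I|)$. It also forces $|qj-pl|\le Cq(y+Y|I|)$. Since $qY|I|\ge1/C$ and the integer $qj-pl$ determines $l$ modulo $q$, at most $CY(y+Y|I|)$ modes occur. So the average number of modes with $|\lambda_k|\le\Lambda$ is at most $CYy=C\Lambda$. Now sum over $\Lambda=1,2,4,\dots$ with weights $\Lambda^{-2}$.
\end{proof}

We will truncate at levels which keep away from the resonant modes. For integers $N'>2N$ put
\[
\Xi_{N,N'}(\nu)=\sum_{N<|l|\le N'}\max\Big\{1,\Big(\frac N{|l|-N}\Big)^{1/2}\Big\}\langle\lambda_k\rangle^{-2}.
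\]
Average the terms with $|l|\le2N$ over $N\in[Y,2Y]$ and use Lemma \ref{l:cusp}(c). This shows that every interval $[Y,2Y]$ with $Y\ge aq/8$ contains an integer $N$ such that
\begin{equation}\label{e:placed}
\frac1{|I|}\int_I\Xi_{N,N'}\,d\nu\le C\log(N'/N)\qquad\text{for all }N'>2N.
\end{equation}
We call such $N$ \emph{well placed}. For every cusp we fix a well placed $N_0\in[aq/8,aq/4]$. Then
\begin{equation}\label{e:depth}
N_0^2|I|\asymp a,\qquad N_0|I|\le C/q .
\end{equation}

Dyadic intervals will be taken half-open when we speak of the one containing a point. Let $J_n(\nu)$ be the dyadic interval of length $2^{-2^n}$ containing $\nu$.

\begin{lemma}\label{l:choose}
For almost every $\nu_*\in\Omega$ there are infinitely many $n$ and corresponding fractions $p/q$, with $q\to\infty$, such that
\[
|\sqrt{\nu_*}-p/q|\le q^{-2},\qquad |J_n(\nu_*)|\le Cq^{-2},\qquad I(p,q,a)\subset J_n(\nu_*)\ \text{ for all }a\ge8 .
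\]
\end{lemma}
\begin{proof}
Put $h=2^{-2^n}$ and $Q=C'h^{-1/2}$. By Dirichlet's theorem every $\omega$ has a reduced approximation with $q\le Q$ and $|\omega-p/q|\le1/(qQ)$. In a fixed interval of frequencies, those admitting such an approximation with $q\le Q/10$ make up a proportion at most $1/5+o(1)$. Hence, in any sufficiently short interval and for large $n$, at least a quarter of all $\nu_*$ have $q>Q/10$ and lie in the middle half of $J_n(\nu_*)$. If $C'$ is large in terms of $\Omega$, the three conditions hold for these $\nu_*$. The set of points for which this happens infinitely often has relative measure at least $1/4$ in every short interval. By the Lebesgue density theorem it has full measure.
\end{proof}

\begin{example}[Counterexample]\label{x:counter}
Let $d=1$, $g=0$, $F=-\epsilon\cos u$ with $0<\epsilon<1$, and $\omega=\sqrt2$. Then $|\lambda_k|\ge1$ for $k\neq0$, so a solution satisfies $\|u-\bar u\|\le\epsilon\|\sin u-\sin\bar u\|\le\epsilon\|u-\bar u\|$. The only solutions are therefore $0$ and $\pi$. Thus the theorem below cannot hold for all Diophantine frequencies. For Liouville frequencies there may be no solution at all, see \cite[Section 2]{FL1}.
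\end{example}

\section{Main theorem}\label{s:main}
\begin{maintheorem}\label{t:main}
Let $F\in C^3(\T^2\times\T^d)$, and let $g\in C^2(\T^2,\R^d)$ have mean zero. For almost every $\omega>0$ at least one of the following holds:
\begin{enumerate}
\item[(i)] the action takes infinitely many values on the solutions of \eqref{eq};
\item[(ii)] every point of $\T^d$ is the mean value of a solution of \eqref{eq}.
\end{enumerate}
In particular, \eqref{eq} has infinitely many geometrically distinct solutions.
\end{maintheorem}

The exceptional null set depends on $F$ and $g$. The case $F=0$ shows that (i) alone is not enough.

Here is the strategy. On a cusp, the problem truncated at $|l|\le N_0$ has no resonance. It therefore has two minimax values $c_0\le c_1$, belonging to the point class and the fundamental class of $\T^d$. Theorem \ref{t:spec}, the main ingredient, says that for most $\nu$ each of them is very close to the action of a true solution. If (i) fails, only finitely many actions are available. On a deep cusp, $c_0$ and $c_1$ must then follow the same one, and follow it so closely that a Lusternik--Schnirelmann argument gives (ii).

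\section{Finite-dimensional case}\label{s:fd}
We start with the saddle point reduction of Amann and Zehnder \cite{AZ}. Put $K=1+\|\nabla^2F\|_\infty$. Let $J$ be an interval of parameters and $N\ge1$. Let $S=-S$ be a finite set of modes with $|l|\le N$, containing $0$, such that all other modes with $|l|\le N$ satisfy $|\lambda_k|\ge2K$ on $J$.

Let $X$ be the space of real trigonometric polynomials with spectrum in $S$, modulo $2\pi\Z^d$. It is the product of $\T^d$ and a Euclidean space. Let $Z=Z^+\oplus Z^-$ be spanned by the other modes with $|l|\le N$, split by the sign of $\lambda_k$ and completed in the norm $\|z\|_*^2=\sum|\lambda_k||z_k|^2$. The \emph{reduction of level $N$ over $J$} is
\begin{equation}\label{e:minmax}
W_\nu(v)=\min_{z^+\in Z^+}\max_{z^-\in Z^-}\A_\nu(v+z^++z^-),\qquad v\in X,\ \nu\in J.
\end{equation}

\begin{lemma}\label{l:red}
There is a unique $u\in v+Z$ with $\Pi_Z(L_\nu u-f(u))=0$, and $W_\nu(v)=\A_\nu(u)$. The function $W$ is $C^1$, its gradient is Lipschitz in $v$, and
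\begin{equation}\label{e:red}
\nabla W_\nu(v)=\Pi_{\le N}(L_\nu u-f(u)),\quad \partial_\nu W_\nu(v)=-P(u)\le-P(v),\quad P(u)\le C(1+P(v)).
\end{equation}
If $u'\in v+Z$ has residual $r=\Pi_Z(L_\nu u'-f(u'))$, then
\begin{equation}\label{e:resid}
|\A_\nu(u')-W_\nu(v)|\le C\sum_k|r_k|^2/|\lambda_k| .
\end{equation}
\end{lemma}
\begin{proof}
In the norm $\|\cdot\|_*$, the gradient of $z\mapsto\A_\nu(v+z)$ is the isometry $z^+-z^-$ plus a map with Lipschitz constant at most $1/2$. So the functional is uniformly convex in $z^+$ and uniformly concave in $z^-$. It has a unique critical point, which realizes \eqref{e:minmax} and is Lipschitz in $v$. Moreover $\|u'-u\|_*^2\le4\sum|r_k|^2/|\lambda_k|$, which gives \eqref{e:resid}. The derivatives of $W$ are the partial derivatives of $\A$ at $u$, because $u$ is critical along $Z$. Finally $z=u-v$ satisfies $2K\|z_t\|\le\|\partial_t(f(u))\|\le C+K\|u_t\|$.
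\end{proof}

\begin{lemma}[Compactness]\label{l:comp}
Let $W^n$ be reductions of levels $N_n\to\infty$, and let $\nu_n\to\nu$. Suppose that $P(v_n)$ is bounded and $\|\nabla W^n_{\nu_n}(v_n)\|\to0$. Then there is a solution $u$ with parameter $\nu$ such that, along a subsequence, $\bar v_n\to\bar u$ and $W^n_{\nu_n}(v_n)\to\A_\nu(u)$.
\end{lemma}
\begin{proof}
Let $u_n$ correspond to $v_n$, lifted so that $\bar u_n$ is bounded. By \eqref{e:red}, $\partial_tu_n$ and $L_{\nu_n}u_n$ are bounded in $L^2$. Since
\[
\|\partial_xu_n\|^2=\nu_n\|\partial_tu_n\|^2+\langle L_{\nu_n}u_n,u_n-\bar u_n\rangle,
\]
the sequence is bounded in $H^1$. A subsequence converges in $L^2$ to a solution $u$. Also $\langle L_{\nu_n}u_n,u_n\rangle=\langle f(u_n),u_n\rangle+o(1)\to\langle L_\nu u,u\rangle$, so the actions converge.
\end{proof}

The next lemma is the monotonicity trick in the form we need.

\begin{lemma}[Deformation]\label{l:def}
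Let $W$ be a reduction of level $N$ over $J=[\nu,\nu']$. Let $\rho>0$, $s=\rho|J|/4$ and $b\in\R$, and let $O\subset\T^d$ be closed. Suppose that $\|\nabla W_\nu\|\ge25\sqrt\rho\,N|J|$ on
\[
U=\{v:\ P(v)\le\rho/2,\ |W_\nu(v)-b|\le2s,\ \dist(\bar v,O)\le\sqrt\rho/N\}.
\]
Then there is an isotopy from the identity to a map $\phi$, supported in $U$ and not increasing $W_\nu$, with the following property. If $W_\nu(v)<b$ and the mean value of $\phi(v)$ lies in $O$, then $W_{\nu'}(\phi(v))<b-s$.
\end{lemma}
\begin{proof}
Choose a locally Lipschitz function $0\le\chi\le1$ supported in $U$, equal to $1$ where $P\le\rho/3$, $|W_\nu-b|\le s$ and $\dist(\bar v,O)\le\sqrt\rho/(2N)$. Let $\phi$ be the time-$s$ flow of $-\chi\nabla W_\nu/\|\nabla W_\nu\|^2$. Points move by at most $\sqrt\rho/(100N)$, so $\sqrt P$ changes by at most $\sqrt\rho/100$.

If $P(\phi(v))\ge\rho/4$, the claim follows from $\partial_\nu W\le-P$. Otherwise $\chi=1$ along the trajectory as long as $W_\nu\ge b-s$, and therefore $W_\nu(\phi(v))<b-s$.
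\end{proof}

All chains are singular chains with coefficients in $\Z/2$. We write $\Ch(\nu,b)$ for the chains in $\{W_\nu<b\}$. These complexes increase with both $\nu$ and $b$.

Now let $I$ be a cusp. Let $W$ be the reduction of level $N_0$ over $I$ for which $S$ consists of the modes with $|l|\le N_0$ and $|\lambda_k|<2K$ somewhere on $I$. By Lemma \ref{l:cusp}(a), $X=\T^d\times E^+\times E^-$ according to the sign of $\lambda_k$, independently of $\nu$. Put $X^+=\T^d\times E^+$ and
\[
C_I=\|F\|_\infty+\sup_{\nu\in I}\sum_{k\ne0,\ |l|\le N_0}|g_k|^2/|\lambda_k| .
\]
By \eqref{e:minmax}, $W$ is within $\|F\|_\infty$ of the quadratic function obtained for $F=0$. Hence $W\ge-C_I$ on $X^+$, while on $\T^d\times E^-$ we have $W\le C_I$ and $W\to-\infty$ at infinity.

Let $\mathfrak a_0,\mathfrak a_1\in H_*(X,X\setminus X^+)\cong H_{*-\dim E^-}(\T^d)$ be the point class and the fundamental class. For $\sigma=0,1$ define
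\[
c_\sigma(\nu)=\lim_{\beta\to-\infty}\ \inf\{b:\ \text{some }\zeta\in\Ch(\nu,b)\text{ with }\partial\zeta\in\Ch(\nu,\beta)\text{ represents }\mathfrak a_\sigma\}.
\]
The infimum increases as $\beta$ decreases. The functions $c_\sigma$ are nonincreasing on $I$, and $|c_\sigma|\le C_I$.

\section{Small divisor problem}\label{s:sd}
We now add a block of high modes. Some of them may be exactly resonant, so we cannot solve for them. Instead we show that they enter in an almost symmetric way.

Let $W$ be a reduction of level $N$ over $J$. Let $R\ge1$ and $N'>2N$, and suppose that
\begin{equation}\label{e:good}
G:=N/\sqrt R\ge2,\qquad |J|\le(N')^{-2},\qquad \Xi_{N,N'}\le G^{0.01}\text{ at some point of }J .
\end{equation}
Call the modes with $N<|l|\le N'$ \emph{new}. Add to $S$ the new modes with $|\lambda_k|<2K$ somewhere on $J$. This gives a reduction $W'$ of level $N'$ on $X\times\R^m$, whose points we write as $(v,y)$.

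\begin{proposition}\label{p:even}
We have $m\le CG^{0.01}$. If $\nu\in J$ and $P(v)+P(y)<R$, then
\[
|W'_\nu(v,y)-W'_\nu(v,-y)|+|W'_\nu(v,0)-W_\nu(v)|\le CG^{-2.12}.
\]
\end{proposition}
\begin{proof}
The new eigenvalues vary by at most $1$ on $J$, so $\Xi_{N,N'}\le CG^{0.01}$ on all of $J$. With $M=NG^{-1/2}$ this gives
\begin{equation}\label{e:two}
\sum_{\text{new}}\langle\lambda_k\rangle^{-2}\le CG^{0.01},\qquad \langle\lambda_k\rangle\ge G^{0.12}/C\quad\text{for }N<|l|\le N+M .
\end{equation}
The bound on $m$ follows.

\emph{The force on the new modes.} Let $u$ correspond to $v$ at level $N$, and put $V=\nabla^2F(t,x,u)$. Write $f_t(u)$ for the explicit $t$-derivative of $f$, evaluated at $u$. Since $\|u_t\|\le C\sqrt R$, the $t$-derivatives of the three functions $f(u)$, $f_t(u)$ and $V$ have norm at most $C\sqrt R$. In particular,
\[
\|\Pi_{>N}f(u)\|\le C/G,\qquad\|\Pi_{>M}V\|\le C\sqrt R/M=CG^{-1/2}.
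\]
Let $|l|>N+M$. In $\partial_t(f(u))=f_t(u)+Vu_t$, only $\Pi_{>M}V$ contributes to the $k$-th coefficient of $Vu_t$, because $u=\Pi_{\le N}u$. Therefore
\[
|f(u)_k|\le\frac CN\Big(\frac{\sqrt R}N+G^{-1/2}\sqrt R\Big)\le CG^{-3/2}.
\]
Treating the ranges $|l|\le N+M$ and $|l|>N+M$ separately, we get from \eqref{e:two}
\begin{equation}\label{e:force}
\Big(\sum_{\text{new}}\langle\lambda_k\rangle^{-2}|f(u)_k|^2\Big)^{1/2}\le CG^{-1.12}.
\end{equation}

\emph{The linear response.} Let $Z''$ be spanned by the new modes which were not added to $S$. Since $|\lambda_k|\ge2K$ on these, there is a unique $w\in y+Z''$ with $\Pi_{Z''}(L_\nu-V)w=0$. It depends linearly on $y$, and $\|w\|\le2\|y\|\le C/G$. The equation for $w$ on $Z''$, together with $|\lambda_k|\le2K+1$ on the added modes, gives
\begin{equation}\label{e:w}
\Big(\sum\langle\lambda_k\rangle^2|w_k|^2\Big)^{1/2}\le C/G .
\end{equation}
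By \eqref{e:two} it follows that $\sum|w_k|\le CG^{-0.995}$ and $\|\Pi_{\le N+M}w\|\le CG^{-1.12}$. Consequently
\begin{equation}\label{e:back}
\|\Pi_{\le N}(Vw)\|\le K\|\Pi_{\le N+M}w\|+C\|\Pi_{>M}V\|\sum|w_k|\le CG^{-1.12}.
\end{equation}

\emph{The action.} We apply \eqref{e:resid} at level $N'$ to $u+w$. Its residual is $-\Pi_Z(Vw)-\Pi_{Z''}f(u)$, up to a term of norm at most $C\|w\|_\infty\|w\|\le CG^{-1.995}$. By \eqref{e:force} and the Cauchy--Schwarz inequality,
\[
\sum_{Z''}|f(u)_k|^2/|\lambda_k|\le CG^{-1.12}\,\|\Pi_{>N}f(u)\|\le CG^{-2.12}.
\]
With \eqref{e:back} we obtain $W'_\nu(v,y)=\A_\nu(u+w)+O(G^{-2.12})$. Since $\langle L_\nu u,w\rangle=0$, Taylor's formula gives
\[
\A_\nu(u+w)=W_\nu(v)-\langle f(u),w\rangle+\tfrac12\langle(L_\nu-V)w,w\rangle+O(\|w\|_\infty\|w\|^2).
\]
The linear term is $O(G^{-2.12})$ by \eqref{e:force} and \eqref{e:w}, and the remainder is smaller. The quadratic term is even in $y$ and vanishes at $y=0$.
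\end{proof}

What matters is that the exponent exceeds $2$. On an interval of length $N^{-2}$, a critical value with kinetic energy $R$ moves by about $G^{-2}$, and the asymmetry is much smaller than this.

\section{Smith theory}\label{s:smith}
In this section $W_\nu$ is any family of continuous functions on a manifold which is nonincreasing in $\nu$. The following notion expresses that all homologically essential critical values near $b$ move down by at least $s$.

\begin{definition}\label{d:desc}
The family \emph{descends by $s$ over $[\nu,\nu']$, at height $b$ and with margin $\Delta>0$}, if every $\zeta\in\Ch(\nu,b)$ with $\partial\zeta\in\Ch(\nu,b-\Delta)$ can be written as
\[
\zeta=\zeta'+\partial\kappa,\qquad\zeta'\in\Ch(\nu',b-s),\quad\kappa\in\Ch(\nu',b+\Delta).
\]
\end{definition}

This always holds for $s\le0$, and it persists if $s$ is decreased or $\Delta$ is increased. The definition makes sense for any family of chain complexes increasing in $\nu$ and $b$.

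\begin{lemma}\label{l:formal}
(a) Suppose that the family descends by $s_\mu\ge0$ over consecutive intervals $J_1,J_2,\dots$, with margin $\Delta$, at all heights in $[b-s,b]$, where $s=\sum s_\mu$. Then it descends by $s$ over their union, at height $b$ and with margin $s+\Delta$.

(b) Suppose that $|W-W'|\le\epsilon$ and that $W'$ descends by $s$ at height $b+\epsilon$ with margin $\Delta$. Then $W$ descends by $s-2\epsilon$ at height $b$ with margin $\Delta+2\epsilon$.
\end{lemma}
\begin{proof}
For (a), apply the definition repeatedly and note that $\partial\zeta'=\partial\zeta$ at each step. For (b), compare the sublevel sets.
\end{proof}

\begin{proposition}\label{p:smith}
Let $D'\subset X\times\R^m$ be open and invariant under $\tau(v,y)=(v,-y)$. Let $W_\nu$ be a $\tau$-invariant family on $D'$. Suppose that it descends by $s_\mu\in[0,\Delta]$ over consecutive intervals $J_\mu$, with margin $\Delta$, at all heights in $[b-s,b+2m\Delta]$, where $s=\sum s_\mu$. Then its restriction to $D'\cap\{y=0\}$ descends by $s-2m\Delta$ over the union $[\nu,\nu']$, at height $b$ and with margin $s+(2m+1)\Delta$.
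\end{proposition}

The loss $2m\Delta$ occurs only once, however many intervals there are. No equivariance is assumed of the chains in the hypothesis.

\begin{proof}
For an invariant open set $U$, the homology of $\widehat U=U\times_{\Z/2}S^m$ is computed by the complex of sums $\sum_{n=0}^m\zeta_n\otimes e_n$ of chains in $U$, with
\[
\partial(\zeta\otimes e_n)=\partial\zeta\otimes e_n+(1+\tau)\zeta\otimes e_{n-1},\qquad e_{-1}=0 .
\]
We stagger the heights of the components. For a parameter $\nu_1$ and a height $b'$ put
\[
\widetilde\Ch(\nu_1,b')=\bigoplus_{n=0}^m\Ch(\nu_1,b_n)\otimes e_n,\qquad b_n=b'+2(m-n)\Delta .
\]
These are subcomplexes. We claim that they descend by $s_\mu$ over $J_\mu=[\nu_1,\nu_2]$ with margin $\Delta$, at every height $b'\in[b-s,b]$.

Let $\tilde\zeta=\sum\zeta_n\otimes e_n\in\widetilde\Ch(\nu_1,b')$ have boundary in $\widetilde\Ch(\nu_1,b'-\Delta)$. Since $\zeta_{n+1}$ lies below $b_n-2\Delta$, we get $\partial\zeta_n\in\Ch(\nu_1,b_n-\Delta)$. So $\zeta_n=\zeta_n'+\partial\kappa_n$ as in Definition \ref{d:desc}, and
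\[
\tilde\zeta+\partial\sum\kappa_n\otimes e_n=\sum\big(\zeta_n'+(1+\tau)\kappa_{n+1}\big)\otimes e_n,\qquad\kappa_{m+1}=0 .
\]
As $\kappa_{n+1}\in\Ch(\nu_2,b_n-\Delta)\subset\Ch(\nu_2,b_n-s_\mu)$, the claim follows.

Now let $\zeta\in\Ch(\nu,b)$ be a chain in the fixed set with $\partial\zeta\in\Ch(\nu,b-s-\Delta)$. Then $\zeta\otimes e_m\in\widetilde\Ch(\nu,b)$ has boundary $\partial\zeta\otimes e_m$. By the claim and Lemma \ref{l:formal}(a), it represents zero in $H_*(\widehat U_1,\widehat U_0)$, where
\[
U_1=\{W_{\nu'}<b+(2m+1)\Delta\},\qquad U_0=\{W_{\nu'}<b-s+2m\Delta\}.
\]
This class is the image of $[\zeta]\times[\R P^m]$ under the inclusion of the closed submanifold $U_1^\tau\times\R P^m\subset\widehat U_1$. The normal bundle of the submanifold is the sum of $m$ tautological line bundles, whose mod $2$ Euler class generates $H^m(\R P^m)$. The inclusion followed by the Gysin map of the submanifold is the cap product with this Euler class. It sends $[\zeta]\times[\R P^m]$ to $[\zeta]\times[\mathrm{pt}]$. Hence $[\zeta]=0$ in $H_*(U_1^\tau,U_0^\tau)$, which is the assertion.
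\end{proof}

\section{From minimax values to periodic solutions}\label{s:spec}
\begin{theorem}\label{t:spec}
There is a constant $G_*$, depending only on $F$, $g$, $d$ and $\Omega$, with the following property. Let $I$ be a cusp and $\sigma\in\{0,1\}$. Let $G\ge G_*$ be such that $R:=N_0^2/G^2\ge1$. Then there are a Borel set $E\subset I$ and a Borel function $\alpha:E\to\R$ such that:
\begin{enumerate}
\item[(a)] for every $\nu\in E$, $\alpha(\nu)$ is the action of a solution with parameter $\nu$;
\item[(b)] $|\alpha-c_\sigma|\le3G^{-2.02}$ on $E$;
\item[(c)] $|I'\setminus E|\le12R^{-1}\osc(c_\sigma,I')+G^{-0.005}|I|$ for every interval $I'\subset I$;
\item[(d)] for all large $n$, $\alpha$ oscillates by at most $4R\,2^{-2^n}$ on each interval $J_n(\nu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $c=c_\sigma$. We take $G_*$ large throughout. All reductions are restricted to the open set $\{P<R\}$ when we speak of descent.

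\emph{Step 1: scales.} Put $\eta_{-1}=G^{-2}$. Choose powers of two $h_0>h_1>\cdots$ such that the numbers $\eta_i=Rh_i$ satisfy
\[
\eta_{i-1}^{1.02}\le\eta_i\le\eta_{i-1}^{1.01}.
\]
We can arrange that every sufficiently small number $2^{-2^n}$ occurs among the $h_i$. Indeed, any ratio of at least $2$ between two values of $\log(1/\eta)$ is a product of factors in $[1.012,1.018]$, and rounding to powers of two hardly changes these factors.

Choose well placed levels $N_{i+1}\in[\frac12h_i^{-1/2},h_i^{-1/2}]$. Put $G_i=N_i/\sqrt R$ and $\delta_i=G_i^{-0.009}$. Then $G_0=G$, $G_i\asymp\eta_{i-1}^{-1/2}$, $\sum\delta_i\le2\delta_0$ and $\sum_{i'\ge i}\eta_{i'}\le2\eta_i$.

Call a dyadic interval $J\subset I$ of length $h_i$ \emph{good} if \eqref{e:good} holds with $(N,N')=(N_i,N_{i+1})$. By \eqref{e:placed}, the other intervals of this length have total measure at most $\delta_i|I|$. On a good interval, Proposition \ref{p:even} gives a dimension $m\le CG_i^{0.01}$ and an error $\epsilon=CG_i^{-2.12}$. Since $\eta_{i+1}\ge\eta_{i-1}^{1.0404}$ and $\eta_{i+1}/\eta_i\le\eta_{i-1}^{0.01}$, we have
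\begin{equation}\label{e:small}
4m\,\eta_{i+1}/\eta_i+5\epsilon/\eta_{i+1}\le\delta_i .
\end{equation}

A \emph{sheet of generation $i$} consists of a dyadic interval $J$ of length $h_i$, a reduction of level $N_i$ over $J$, a height $b$ and a number $0<s(J)\le\eta_i/4$. We require that the reduction does \emph{not} descend by $s(J)$ over $J$ at height $b$ with margin $\eta_i$. We construct a tree of sheets.

\emph{Step 2: the first generation.} For a dyadic interval $J=[\nu,\nu']\subset I$ of length $h_0$ with $\nu^-:=\nu-2h_0\in I$, put
\[
s(J)=c(\nu^-)-c(\nu')+\delta_0\eta_0,\qquad b=c(\nu^-)+\delta_0\eta_0/2 .
\]
If $s(J)>\eta_0/4$, we \emph{stop} $J$. Otherwise these data, with the reduction $W$ of the cusp, form a sheet.

To see this, take a representative $\zeta\in\Ch(\nu^-,b)$ of $\mathfrak a_\sigma$ with boundary below an arbitrarily low height $\beta$. After subdivision, $\zeta=\zeta_1+\zeta_2$ with $\zeta_1$ in $\{P<R\}$ and $\zeta_2$ in $\{P>R/2\}$. By \eqref{e:red}, $\zeta_2\in\Ch(\nu,b-\eta_0)$, and so $\partial\zeta_1\in\Ch(\nu,b-\eta_0)$. If $W$ descended by $s(J)$, then $\zeta_1'+\zeta_2\in\Ch(\nu',b-s(J))$ would represent $\mathfrak a_\sigma$ with the same boundary. This gives $c(\nu')\le b-s(J)$, which is false.

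\emph{Step 3: the next generation.} Consider a sheet $(J,W,b,s(J))$ of generation $i$. If $J$ is not good, we discard it. Otherwise let $W'$ be the reduction of level $N_{i+1}$ from Section \ref{s:sd}.

For each dyadic $J'\subset J$ of length $h_{i+1}$, let $s^*(J')$ be the supremum of the numbers in $[0,\eta_{i+1}/4]$ by which $W'$ descends over $J'$, with margin $\eta_{i+1}$, at all heights in $[b-\eta_i,b+\eta_i]$. We claim that
\begin{equation}\label{e:super}
\sum_{J'\subset J}s^*(J')\le s(J)+\delta_i\eta_i .
\end{equation}

The even part $\overline W(v,y)=\frac12(W'(v,y)+W'(v,-y))$ is nonincreasing in $\nu$. On $\{P<R\}$ it is within $\epsilon$ of $W'$, and its restriction to $y=0$ is within $\epsilon$ of $W$. By Lemma \ref{l:formal}(b), $\overline W$ descends by $\max(s^*(J')-3\epsilon,0)$ over $J'$, with margin $\Delta=2\eta_{i+1}$, at all heights within $\eta_i/2$ of $b$. Let $\bar s\le\eta_i/4$ be the sum of these amounts.

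Apply Proposition \ref{p:smith} at height $b+\epsilon$, and then Lemma \ref{l:formal}(b) again. We find that $W$ descends over $J$ by $\bar s-2m\Delta-2\epsilon$, at height $b$ and with margin $\bar s+(2m+1)\Delta+2\epsilon\le\eta_i$. Since we started from a sheet,
\[
\bar s<s(J)+4m\eta_{i+1}+2\epsilon .
\]
There are $\eta_i/\eta_{i+1}$ intervals $J'$, so $\sum s^*(J')\le\bar s+3\epsilon\eta_i/\eta_{i+1}$. Now \eqref{e:super} follows from \eqref{e:small}.

Put $s(J')=s^*(J')+\delta_i\eta_{i+1}$. If $s(J')>\eta_{i+1}/4$, we stop $J'$. Otherwise, by the definition of $s^*$, we can choose a height $b'$ with $|b'-b|\le\eta_i$ such that $(J',W',b',s(J'))$ is a sheet of generation $i+1$.

\emph{Step 4: the limit.} Let $E$ be the set of points which lie in a sheet of every generation. For $\nu\in E$ the heights $b_i$ of these sheets converge to a number $\alpha(\nu)$, and $|\alpha(\nu)-b_i|\le2\eta_i$. This gives (d). It also gives (b), because $|b_0-c(\nu)|\le\eta_0/4$ and $\eta_0\le G^{-2.02}$.

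For (c), consider the intervals of Step 2 with $[\nu^-,\nu']\subset I'$. They cover $I'$ up to measure $4h_0\le\delta_0|I|$, by \eqref{e:depth}. Their numbers $s(J)$ add up to at most $3\osc(c,I')+\delta_0R|I|$. By \eqref{e:super}, passing from generation $i$ to $i+1$ increases the sum of $s$ over the current sheets and all stopped intervals by at most $2\delta_iR|I|$. A stopped interval has $|J|<4s(J)/R$. Hence the stopped intervals have total measure at most $12R^{-1}\osc(c,I')+20\delta_0|I|$. The discarded ones have total measure at most $2\delta_0|I|$. This proves (c).

For (a), apply Lemma \ref{l:def} to a sheet of generation $i$, with $\rho=R$ and $O=\T^d$. The isotopy of that lemma would preserve $\{P<R\}$ and fix everything below $b_i-\eta_i$. So it would make the reduction descend by $\eta_i/4$, which is impossible. Hence, at the left endpoint of the sheet, there is a point $v_i$ with
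\[
P(v_i)\le R,\qquad|W(v_i)-b_i|\le\eta_i,\qquad\|\nabla W(v_i)\|\le25G_i\eta_i\le C/G_i .
\]
Lemma \ref{l:comp} gives a solution with action $\alpha(\nu)$.
\end{proof}

\section{Kink--antikink pairs}\label{s:kink}
We compare the two minimax values of a cusp $I=I(p,q,a)$. The first lemma is the Lusternik--Schnirelmann argument with control of the kinetic energy.

\begin{lemma}\label{l:ls}
We have $c_0\le c_1$. Let $\nu<\nu'$ in $I$ and $\rho>0$ satisfy $c_1(\nu)-c_0(\nu')<\rho(\nu'-\nu)/4$. Then for every $\xi\in\T^d$ there is $v\in X$ with
\[
P(v)\le\rho,\qquad\dist(\bar v,\xi)\le\sqrt\rho/N_0,\qquad\|\nabla W_\nu(v)\|\le25\sqrt\rho\,N_0|I| .
\]
\end{lemma}
\begin{proof}
The generator of $H^d(\T^d)$ has a cocycle supported in any neighbourhood of $\xi$. Capping a finely subdivided representative of $\mathfrak a_1$ with it gives a representative of $\mathfrak a_0$. The new chain lies in the part of the old one near $\{\bar v=\xi\}$, and its boundary lies in the old boundary. In particular $c_0\le c_1$.

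Suppose that there is no $v$ as claimed. Put $s=\rho(\nu'-\nu)/4$ and choose $b$ with $c_1(\nu)<b<c_0(\nu')+s$. Take a representative of $\mathfrak a_1$ in $\Ch(\nu,b)$ with arbitrarily low boundary, and deform it by Lemma \ref{l:def} with $O=\{\xi\}$. By compactness, the part of the deformed chain over a small neighbourhood of $\xi$ lies in $\{W_{\nu'}<b-s\}$. Capping gives $c_0(\nu')\le b-s$, a contradiction.
\end{proof}

The second lemma has no analogue for the pendulum. We sweep out the torus by creating a kink--antikink pair, moving the two walls around the circle, and letting them annihilate.

\begin{lemma}\label{l:sweep}
For all $\epsilon,\vartheta>0$ there is $a_*$ such that, if $q\ge a\ge a_*$, then
\[
c_1(\nu')\le c_0(\nu)+\epsilon\qquad\text{for all }\nu,\nu'\in I\text{ with }\nu'-\nu\ge\vartheta|I| .
\]
\end{lemma}
\begin{proof}
For $\theta\in[0,2\pi]^d$ let $\hat w_\theta:\T\to2\pi\Z^d$ have the components $2\pi\mathbf 1_{[0,\theta_i]}$. Let $w_\theta$ be its Fej\'er mean of degree $D$, evaluated at $qt+px$. Then $w_\theta$ has mean value $\theta$. Modulo $2\pi\Z^d$ it depends continuously on $\theta\in\T^d$. Since $F$ is periodic and Fej\'er means converge in $L^1$, we can fix $D=D(\epsilon)$ such that
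\[
\Big|\int F(t,x,u+w_\theta)-F(t,x,u)\Big|\le\epsilon/2\qquad\text{for all }u\text{ and }\theta .
\]

The nonzero modes of $w=w_\theta$ are $n(q,p)$ with $1\le|n|\le D$. Their eigenvalues are $(p^2/q^2-\nu)l^2\in(0,CD^2/a]$. For large $a$ they therefore belong to $E^+$. Moreover $|\langle g,w\rangle|\le C/q$ and $P(w)\le CD^2q^2$. For every $u$,
\begin{align*}
\tfrac12\langle L_{\nu'}(u+w),u+w\rangle-\tfrac12\langle L_\nu u,u\rangle
&=-(\nu'-\nu)P(u)+(p^2/q^2-\nu')\big(\langle u_t,w_t\rangle+P(w)\big)\\
&\le C|I|P(w)/\vartheta\le CD^2/(\vartheta a).
\end{align*}
Here we used $0<p^2/q^2-\nu'\le C|I|$ and completed the square in $u_t$. For large $a$ it follows that $\A_{\nu'}(u+w_\theta)\le\A_\nu(u)+\epsilon$. By \eqref{e:minmax},
\[
W_{\nu'}(v+w_\theta)\le W_\nu(v)+\epsilon\qquad\text{for all }v\in X,\ \theta\in\T^d .
\]

The map $(v,\theta)\mapsto v+w_\theta$ preserves the $E^-$-component, and it is homotopic through such maps to $(v,\theta)\mapsto v+\theta$. If $\zeta$ represents $\mathfrak a_0$, then the image of $\zeta\times[\T^d]$ thus represents $\mathfrak a_1$. The heights of the chain and of its boundary rise by at most $\epsilon$.
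\end{proof}

\section{Completing the proof}\label{s:end}
\begin{proof}[Proof of Main Theorem \ref{t:main}]
It suffices to consider $\nu\in\Omega$. For each cusp, each $\sigma$ and each admissible power of two $G$, fix a function $\alpha$ as in Theorem \ref{t:spec}. This is a countable family. Let $\Sigma(\nu)$ be the set of values at $\nu$ of those members which are defined there. If $\Sigma(\nu)$ is infinite, then (i) holds.

The set where $\Sigma(\nu)$ is finite is a countable union of Borel sets $B$ of the following kind. There are members $\alpha_1,\dots,\alpha_r$ of the family and a number $\delta>0$ such that, on $B$,
\[
\Sigma(\nu)=\{\alpha_1(\nu),\dots,\alpha_r(\nu)\},\qquad|\alpha_\iota(\nu)-\alpha_{\iota'}(\nu)|\ge\delta\quad\text{for }\iota\ne\iota' .
\]
Almost every $\nu_*\in B$ is a density point of $B$, satisfies Lemma \ref{l:choose}, and has $\omega_*=\sqrt{\nu_*}$ Diophantine as in Lemma \ref{l:cusp}(b). We prove (ii) at such a point.

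We first choose a large power of two $G_1\ge G_*$, in terms of $r$ and $\delta$. Then we choose a large $a$. Finally we let $n\to\infty$ along the sequence of Lemma \ref{l:choose}, and consider the cusps $I=I(p,q,a)\subset J_n(\nu_*)$. These satisfy $|J_n(\nu_*)|\le Ca|I|$, which has two consequences. First, $|I\setminus B|=o(|I|)$. Second, by Theorem \ref{t:spec}(d),
\begin{equation}\label{e:lip}
\osc(\alpha_\iota,I\cap B)\le C_1|I|\qquad(\iota=1,\dots,r),
\end{equation}
with $C_1\ge1$ independent of $n$. Also, once $q\ge a$, Lemma \ref{l:cusp}(b) gives $|c_\sigma|\le C_I\le C_0$, with $C_0$ independent of both $a$ and $n$.

\emph{The minimax values follow the $\alpha_\iota$.} Apply Theorem \ref{t:spec} with $G=G_1$ to $c_0$ and $c_1$. By (c) and \eqref{e:depth}, each of the two exceptional sets has measure at most
\[
\big(CC_0G_1^2/a+G_1^{-0.005}\big)|I|\le|I|/8 .
\]
So on at least half of $I$ we are in $B$ and both functions of the theorem are defined. Their values belong to $\Sigma(\nu)$; in particular $r\ge1$. By the pigeonhole principle there are indices $\iota_0,\iota_1$ and a set $B_{G_1}\subset I\cap B$ of measure at least $|I|/(2r^2)$ such that, for $G=G_1$,
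\begin{equation}\label{e:track}
|c_\sigma-\alpha_{\iota_\sigma}|\le3G^{-2.02}\quad\text{on }B_G,\qquad\sigma=0,1 .
\end{equation}

\emph{Improving the accuracy.} We continue with $G=2G_1,4G_1,\dots$, for as long as $G^{-2.01}\ge2C_1|I|$. Suppose that $B_{G/2}$ has been constructed, and let $I'$ be the interior of its convex hull. Since $c_\sigma$ is monotone, \eqref{e:lip} and \eqref{e:track} give
\[
\osc(c_\sigma,I')\le C_1|I|+6(G/2)^{-2.02}\le G^{-2.01}.
\]
For $R=N_0^2/G^2$ we have $R|I|\ge G^{-2}\ge|I|$ by \eqref{e:depth}. So Theorem \ref{t:spec} applies, and each of its two exceptional sets meets $I'$ in measure at most $13G^{-0.005}|I|$. Remove these sets from $B_{G/2}$ to obtain $B_G$.

At a point of $B_G$, the new function approximating $c_\sigma$ takes a value in $\Sigma(\nu)$ within $6(G/2)^{-2.02}<\delta$ of $\alpha_{\iota_\sigma}(\nu)$. This value is therefore $\alpha_{\iota_\sigma}(\nu)$, and \eqref{e:track} holds for $G$.

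If $G_1$ is large, the total measure removed is at most $|I|/(4r^2)$. For the last value of $G$ we have $G^{-2.02}\le CC_1|I|$. Hence there are $\nu<\nu'$ in $I\cap B$ such that
\begin{equation}\label{e:final}
\nu'-\nu\ge|I|/(8r^2),\qquad|c_\sigma-\alpha_{\iota_\sigma}|\le CC_1|I|\quad\text{at }\nu\text{ and }\nu' .
\end{equation}

\emph{Conclusion.} We may assume that $a\ge a_*$ in Lemma \ref{l:sweep}, for $\epsilon=\delta/2$ and $\vartheta=1/(8r^2)$. Then
\[
c_0(\nu')\le c_1(\nu')\le c_0(\nu)+\delta/2 .
\]
By \eqref{e:lip} and \eqref{e:final}, $|\alpha_{\iota_1}(\nu')-\alpha_{\iota_0}(\nu')|\le\delta/2+CC_1|I|$. This is less than $\delta$ for large $n$, so $\iota_0=\iota_1$. Using \eqref{e:lip} and \eqref{e:final} once more, we get
\[
c_1(\nu)-c_0(\nu')\le CC_1|I|<\rho(\nu'-\nu)/4
\]
for a constant $\rho$ independent of $n$.

Let $\xi\in\T^d$. Lemma \ref{l:ls} and \eqref{e:depth} give points $v_n$ with $P(v_n)\le\rho$, $\bar v_n\to\xi$ and $\|\nabla W_\nu(v_n)\|\le C\sqrt\rho/q\to0$. As $n\to\infty$ we have $N_0\to\infty$ and $\nu\to\nu_*$. By Lemma \ref{l:comp} there is a solution with parameter $\nu_*$ and mean value $\xi$.
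\end{proof}

\section{A cup-length estimate}\label{s:cup}
So far we have considered contractible maps $\T^2\to\T^d$. Any other homotopy class consists of maps $t\,n_0+x\,n_1+u$ with $n_0,n_1\in\Z^d$ and $u$ contractible. Such a map solves \eqref{eq} exactly when $u$ solves the equation with potential $F(t,x,tn_0+xn_1+u)$, which is again of class $C^3$ on $\T^2\times\T^d$. There are countably many classes, so the Main Theorem gives the following.

\begin{corollary}
For almost every $\omega>0$, equation \eqref{eq} has infinitely many solutions in every homotopy class of maps $\T^2\to\T^d$. In particular, each class contains at least $\mathrm{cl}(\T^d)=d+1$ solutions, and at least $\dim H_*(\T^d)=2^d$, whether or not they are degenerate.
\end{corollary}

\begin{corollary}
Let $A\in C^3(\T^2)$, and let $g\in C^2(\T^2)$ have mean zero. For almost every $T=2\pi/\omega$, the forced sine-Gordon equation
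\[
\varphi_{tt}-\varphi_{xx}=A(\omega t,x)\sin\varphi+g(\omega t,x),\qquad x\in\R/2\pi\Z,
\]
has infinitely many $T$-periodic solutions of finite energy, no two of which differ by a multiple of $2\pi$.
\end{corollary}

\end{document}
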